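\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\isoto}{\xrightarrow{\ \sim\ }}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\ms}{ss}
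\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Int}{Int}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\enum}{\end{enumerate}}

\title{Sheaf quantization of $C^0$-Lagrangian submanifolds\\
and the theorems of Gromov and Chekanov}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $N$ be a manifold of dimension $n$ and let $L$ be a compact
$C^0$-Lagrangian submanifold of $T^*N$, that is, a compact set which is
locally the image of $\R^n$ by a symplectic homeomorphism. We attach to $L$ a
class $\lambda_L\in H^1(L;\R)$ which extends the Liouville class of smooth
Lagrangian submanifolds. We prove that the displacement energy of $L$ is
always positive, and that $L$ cannot be displaced when $\lambda_L=0$. In
particular, a compact $C^0$-Lagrangian submanifold of $\R^{2n}$ has positive
first Betti number, and there is no $C^0$-Lagrangian sphere in $\R^{2n}$ for
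$n\geq2$.
\end{abstract}

\section*{Introduction}
By the Gromov--Eliashberg theorem, a diffeomorphism which is a uniform limit of
symplectic maps is symplectic. This leads to the notion of a symplectic
homeomorphism. Humili\`ere, Leclercq and Seyfaddini~\cite{HLS15} used it to
define $C^0$-Lagrangian submanifolds: these are the subsets which can be
straightened to $\R^n\subset\R^{2n}$, near each of their points, by a
symplectic homeomorphism. They proved that a smooth submanifold with this
property is Lagrangian.

The definition is local, and the question is whether the global rigidity of
Lagrangian submanifolds survives. The two basic statements are Gromov's
theorem~\cite{Gr85}, that a compact Lagrangian submanifold of $\R^{2n}$ is
never exact, and Chekanov's theorem~\cite{Ch98}, that its displacement energy
is positive. The answer is not a formality. For example, symplectic
homeomorphisms may change the area of a disc~\cite{BO16}, and they violate the
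Arnold conjecture~\cite{BHS18}.

The rigidity results known to us concern objects which come with a
\emph{global} smooth approximation. This is the case for the Lagrangian
intersection theorem of~\cite{BHS22}, for the $C^0$-rigidity of the area and
Maslov classes~\cite{MO21}, and for the sheaf quantization of Hamiltonian and
contact homeomorphisms~\cite{AI24,GV24,AIKL}, applied to Jordan curves
in~\cite{AIa,AIb}. For a general $C^0$-Lagrangian submanifold, the smooth discs
which approximate it in two different charts have no reason to fit together.
Moreover, the Liouville form need not have a continuous primitive on it, even
locally, as one sees on a plane spiral. To our knowledge, it was not known
whether $\R^6$ contains a $C^0$-Lagrangian sphere.

In this paper we extend both theorems to all compact $C^0$-Lagrangian
submanifolds $L$ of a cotangent bundle $T^*N$. We define the Liouville class
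$\lambda_L\in H^1(L;\R)$ (Proposition~\ref{pro:class}). We prove that $L$ has
positive displacement energy (Theorem~\ref{th:chekanov}) and that $L$ is
non-displaceable if $\lambda_L=0$ (Theorem~\ref{th:gromov}). Hence
$H^1(L;\R)\neq0$ when $L\subset\R^{2n}$.

The tool is the quantization of Hamiltonian isotopies of Guillermou, Kashiwara
and Schapira~\cite{GKS}, which we use twice. First, we quantize each smooth
approximation of a chart of $L$. Rather than passing to the limit, we keep the
whole sequence of sheaves, and we neglect the sequences whose torsion tends to
zero. Two charts then give the same germ, up to a translation and a shift.
Second, the morphisms which \cite{GKS} attaches to non-negative isotopies turn a
partition of unity on $T^*N$ into a filtration of functors. This filtration
allows us to glue the germs.

The general plan comes from Guillermou's quantization of smooth exact
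Lagrangians~\cite{Gu23}, see also~\cite{NS20}: one builds a microlocal object,
realizes a double of it by a sheaf, and moves the two copies apart. There the
last two steps rely on the smooth Legendrian lift of $L$, which we do not
have, and we replace them by algebraic arguments. The idea that Tamarkin's
category becomes local on $T^*N$ modulo a small energy is also not new,
see~\cite{Ta15,IK23}.

\section{Tamarkin categories, after~\cite{Ta,GKS}}
This section collects the known results that we use. We set $\cor=\Z/2\Z$. Let
$N$ be a connected manifold of dimension $n\geq1$. We set $X=T^*N$, we denote
by $0_N$ the zero-section, and we fix a complete Riemannian metric on $X$.
Derived categories are regarded as stable $\infty$-categories, and $\Hom^j$
stands for $H^j\RHom$.

\subsection{Translations and microsupport (\cite{Ta,GS14,KSZ})}
Let $\star$ be the convolution in the variable $t\in\R$. We denote by $\cT_N$
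the category of complexes of sheaves $F$ on $N\times\R$ such that
$F\star\cor_{[0,\infty[}\isoto F$. The category $\cT_\pt$ is symmetric monoidal
and acts on $\cT_N$. A functor is called \emph{linear} if it is exact and
commutes with this action. We set
\[
E=E_N=\cor_{N\times[0,\infty[},\qquad T_aF=F\star\cor_{[a,\infty[}.
\]
For $a\geq0$ there is a natural morphism $\tau_a\colon F\to T_aF$. Two objects
$F,G$ are \emph{$\delta$-interleaved} if there are morphisms $F\to T_\delta G$
and $G\to T_\delta F$ whose two compositions are $\tau_{2\delta}$.

For $\eps>0$ we set $Q_\eps=\cor_{[-\eps,0[}[1]$ and $F/\eps=F\star Q_\eps$.
There is a distinguished triangle
\[
T_{-\eps}F\xrightarrow{\ \tau_\eps\ }F\xrightarrow{\ \iota\ }F/\eps
\xrightarrow{\ +1\ }.
\]
Since $\tau_\eps$ vanishes on $Q_\eps$, the morphism
$\iota/\eps\colon F/\eps\to(F/\eps)/\eps$ has a functorial left inverse, which
we denote by $m$.

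Let $\mathrm{SS}(F)$ be the microsupport of $F$ (see~\cite{KS90}). We denote by
$\ms(F)\subset X$ the closure of
$\{(x;\xi/\sigma)\,;\,(x,t;\xi,\sigma)\in\mathrm{SS}(F),\ \sigma>0\}$. It is
empty only if $F\simeq0$, it satisfies the triangular inequality, and
$\ms(F\star M)\subset\ms(F)$ for $M\in\cT_\pt$.

\subsection{Localization (\cite{Ta,KSZ,GV24})}
\begin{theorem}\label{th:sep}
\bnum
\item If $\ms(F)$ and $\ms(G)$ are disjoint and one of them is compact, then
$\RHom(F,G)\simeq0$.
\item Let $Z\subset X$ be closed. If $\RHom(F,G)\simeq0$ for all $F$ with
$\ms(F)\cap Z=\emptyset$, then $\ms(G)\subset Z$.
\enum
\end{theorem}
Part (i) is Tamarkin's separation theorem. Part (ii) follows from the
description of the microsupport by lenses in~\cite[\S3]{GV24}.

For $U$ open in $X$, let $\cT(U)$ be the quotient of $\cT_N$ by the objects $F$
with $\ms(F)\cap U=\emptyset$. By Theorem~\ref{th:sep}~(i),
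\begin{equation}\label{eq:inside}
\RHom(F,G)\isoto\RHom_{\cT(U)}(F,G)\quad
\text{if $\ms(G)$ is a compact subset of $U$.}
\end{equation}

\subsection{Hamiltonian isotopies (\cite{GKS})}
Our Hamiltonians are constant, at each time, outside a fixed compact set.
Signs are chosen so that the constant $a$ is quantized by $T_a$.

\begin{theorem}\label{th:gks}
A Hamiltonian $\{H_s\}_{s\in[0,1]}$ with time-one map $\psi$ defines a linear
autoequivalence $K$ of $\cT_N$ with the following properties.
\bnum
\item One has $\ms(KF)=\psi(\ms(F))$. The sheaf $KE$ is simple along a
Legendrian lift of $\psi(0_N)$ and vanishes for $t\ll0$.
\item If $\int_0^1(\max H_s-\min H_s)\,ds<e$, then $\tau_e\colon\id\to T_e$
factors through $T_bK$ for some $b\in\R$.
\item If $H\geq0$, there is a morphism of linear functors $\id\to K$. It is an
isomorphism on $F$ when $\ms(F)$ is disjoint from the support of $H$.
\item Write $K_g$ for the functor defined by an autonomous Hamiltonian $g$.
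For $g\leq g'$, {\rm(iii)} applied to the path of time-one maps of
$g+s(g'-g)$ gives a morphism $K_g\to K_{g'}$. These morphisms are compatible
with composition. If $g$ and $g'$ are constants, one gets $\tau_{g'-g}$.
\enum
\end{theorem}
See~\cite[Th.~3.7, Rem.~3.9, Prop.~4.8, Prop.~A.6]{GKS}, together
with~\cite{AI20,AI24} for (ii) and~\cite{Ku23,KSZ} for (iv). We call $K$ a
quantization of $\psi$. The Hamiltonian generating the path in (iv) is the
average of $g'-g$ along the trajectories of length one of $g+s(g'-g)$.

\subsection{Barcodes (\cite{KS18,BL15,AI20})}
A \emph{finite barcode} is a finite direct sum of bars $\cor_{[a,b[}[d]$, with
$-\infty<a<b\leq\infty$. A constructible object of $\cT_\pt$ which has finitely
many singular points and vanishes for $t\ll0$ is a finite barcode.

For a finite barcode $M$ and $\eta>0$, let $\nu_\eta(M)$ be the number of
finite end points of the bars of length $>\eta$. The convolution of two bars of
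finite lengths $l\leq l'$ is a sum of two bars of length $l$. This gives the
first formula below, and the second one is the stability theorem:
\begin{align}
&\nu_\eta(M\star M')=\nu_\eta(M)\,\nu_\eta(M'),\label{eq:mult}\\
&\nu_{\eta+2\delta}(M)\leq\nu_\eta(M')\quad
\text{if $M$ and $M'$ are $\delta$-interleaved.}\label{eq:stab}
\end{align}
The next lemma is the homotopy estimate of~\cite[\S4]{AI20} (see
also~\cite{GV24}), applied to the inverse image of $F$ by the linear
contraction of $B$ onto $x$.

\begin{lemma}\label{le:small}
Let $B\subset\R^n$ be an open ball. There is a constant $C$ such that, for any
$\delta>0$, any $x\in B$ and any $F\in\cT_B$ with
$\ms(F)\subset\{|\xi|\leq\delta\}$, the objects $F$ and
$E_B\star(F|_{\{x\}\times\R})$ are $C\delta$-interleaved.
\end{lemma}

\subsection{Sheaves and compact subsets (\cite[\S7.2, \S7.3.4]{Lu09})}
\label{sec:ksheaf}
We shall meet sheaves of complexes, of spaces and of $\infty$-categories on a
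topological manifold. Isomorphisms between them are detected on the stalks.
The sections on a compact set $A$ are the colimit of the sections on the
neighborhoods of $A$.

Conversely, consider a presheaf of complexes on the compact subsets. Assume
that it vanishes on $\emptyset$, that its value on $A$ is the colimit of its
values on the compact neighborhoods of $A$, and that it has the Mayer--Vietoris
property for two compact sets. Then it comes from a sheaf
(\cite[Th.~7.3.4.9]{Lu09}).

\section{Microlocal partitions of unity}

\begin{proposition}\label{pro:part}
Let $O_1,\dots,O_r$ be an open covering of $X$ whose members, except one, are
relatively compact. There exist closed sets $Z_i\subset O_i$ covering $X$ and a
constant $C$ with the following property. For all small $\eps>0$ there are
linear endofunctors of $\cT_N$ and morphisms
\[
0=P_0\to P_1\to\dots\to P_r=(\,\cdot\,)/\eps
\]
such that the functors $C_i=\Cone(P_{i-1}\to P_i)$ satisfy:
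\bnum
\item $\ms(C_iF)$ is contained in $Z_i$ and in the $C\eps$-neighborhood of
$\ms(F)$,
\item $C_i$ factors through $\cT(O_i)$.
\enum
\end{proposition}
\begin{proof}
Let $\{f_i\}$ be a partition of unity subordinate to the covering, and let
$Z_i\subset O_i$ be a closed neighborhood of the support of $f_i$. Set
$g_i=\eps(f_1+\dots+f_i-1)$. These functions are constant outside a compact
set, and $-\eps=g_0\leq\dots\leq g_r=0$. We define
$P_i=\Cone(K_{g_0}\to K_{g_i})$. Then $P_r=(\,\cdot\,)/\eps$ and
$C_i=\Cone(K_{g_{i-1}}\to K_{g_i})$.

(i) All the flows involved move points by $O(\eps)$, which gives the second
inclusion. For $\eps$ small it also shows that $C_iF=\Cone(F'\to KF')$, where
$F'=K_{g_{i-1}}F$ and $K$ quantizes a non-negative Hamiltonian supported in
$Z_i$. Let $G$ satisfy $\ms(G)\cap Z_i=\emptyset$. Then $G\isoto KG$. Since $K$
is an equivalence, naturality gives $\RHom(G,F')\isoto\RHom(G,KF')$. Hence
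$\ms(C_iF)\subset Z_i$ by Theorem~\ref{th:sep}~(ii).

(ii) The sets $Z_i$ and $X\setminus O_i$ are at positive distance, since one of
them is compact. By (i), for $\eps$ small, $C_iF\simeq0$ whenever
$\ms(F)\cap O_i=\emptyset$.
\end{proof}

We deduce a substitute for the microlocal stalk along the zero-section.

\begin{lemma}\label{le:cut}
Let $p\in0_N$ and let $U$ be a small open neighborhood of $p$. There exist a
neighborhood $U'=B\times\{|\xi|<r\}$ of $p$ in $U$, where
$j\colon B\hookrightarrow N$ is a coordinate ball, and, for all small $\eps>0$,
a linear functor $R\colon\cT(U)\to\cT_B$ such that:
\bnum
\item $j_!R(F)\simeq F/\eps$ in $\cT(U')$, functorially in $F\in\cT(U)$,
\item $R(E)\simeq E_B/\eps$,
\item if $\ms(F)\cap U\subset\{|\xi|\leq\delta\}$ with $\delta\leq r/2$, then
$\ms(R(F))\subset\{|\xi|\leq\delta\}$,
\item if $K$ is as in Theorem~\ref{th:gks}, then $R(KE)|_{\{x\}\times\R}$ is a
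finite barcode for almost all $x\in B$.
\enum
\end{lemma}
\begin{proof}
Choose $U_1=B_1\times\{|\xi|<r\}\Subset U$ containing $p$, and a ball
$B\Subset B_1$ centered at $p$. Apply Proposition~\ref{pro:part} to $O_1=U$ and
$O_2=X\setminus\overline{U_1}$, and set $R(F)=(C_1F)|_{B\times\R}$.

The cone of $C_1F\to F/\eps$ is $C_2F$, whose microsupport does not meet $U_1$.
This gives (i). The set $\ms(C_2E)$ is moreover $C\eps$-close to $0_N$, so it
does not meet $T^*B$. This gives (ii).

In the situation of (iii), let $z\in\ms(C_1F)\cap T^*B$. Then $z\in Z_1$, and
$z$ is $C\eps$-close to a point of $\ms(F)$. For $\eps$ small this point lies
in $U$. Hence $z\in U_1$, and therefore $z\in\ms(F/\eps)\subset\ms(F)$.

Finally, $C_1KE$ is the cone of a morphism between two sheaves of the form
$K'E$. For almost all $x$, the fiber $T^*_xN$ meets the two corresponding
Lagrangians transversally, in finitely many points. Then (iv) follows from
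Theorem~\ref{th:gks}~(i).
\end{proof}

\section{Sequences of sheaves}

\subsection{Localization by null sequences}
We fix a non-principal ultrafilter $\omega$ on $\N$. A property holds \emph{for
almost all $k$} if it holds on a set belonging to $\omega$. A real sequence is
\emph{infinitesimal} if its $\omega$-limit is zero.

Let $U\subset X$ be open. A sequence $F=(F_k)_k$ of objects of $\cT_N$ is
\emph{null on $U$} if, for each real $\delta>0$, the morphism
$\tau_\delta(F_k)$ vanishes in $\cT(U)$ for almost all $k$. By a diagonal
argument, it is equivalent to ask this for one infinitesimal sequence
$\delta=(\delta_k)_k$. Orders of torsion are subadditive in distinguished
triangles, so these sequences form a thick subcategory.

\begin{definition}
We denote by $\cS(U)$ the quotient of $\prod_k\cT_N$ by the sequences which are
null on $U$. We denote by $\cM$ the sheaf of stable $\infty$-categories on $X$
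associated with the presheaf $\cS$.
\end{definition}

The stalk of $\cM$ at $q$ is $\cS_q=\varinjlim_{U\ni q}\cS(U)$. We have
\begin{equation}\label{eq:hom}
\Hom^j_{\cS(U)}(F,G)\simeq\varinjlim_\delta\ \prod\nolimits_\omega
\Hom^j_{\cT(U)}(F_k,T_{\delta_k}G_k),
\end{equation}
where $\prod_\omega$ is the ultraproduct and $\delta$ runs over the
non-negative infinitesimal sequences. Indeed, the cones of the morphisms
$G\to T_\delta G$ are null, and the right-hand side is a cohomological functor
of $F$ which vanishes on null sequences. In particular, $F\simeq G$ in $\cS(U)$
if and only if, for each real $\delta>0$, the objects $F_k$ and $G_k$ are
$\delta$-interleaved in $\cT(U)$ for almost all $k$.

We write $\cS_\pt$ for the same construction over a point. Objects are
identified with constant sequences, and linear functors are applied term by
term. Thus $\cT_\pt$ acts on $\cS$ and on $\cM$, and $C_i$ induces a functor
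$\cS(O_i)\to\cS(X)$. We say that $F$ is \emph{carried by} a closed set $Z$ if
$\ms(F_k)\subset Z$ for all $k$. By~\eqref{eq:hom},
Theorem~\ref{th:sep}~(i) and~\eqref{eq:inside} extend to sequences.

\subsection{Lifting of morphisms}

\begin{proposition}\label{pro:mv}
Let $F,G\in\cS(X)$ and let $A\subset X$ be compact. Then
\begin{equation}\label{eq:mv}
\varinjlim_{\eps\to0}\ \varinjlim_{U\supset A}\RHom_{\cS(U)}(F,G/\eps)
\isoto\varinjlim_{\eps\to0}\RHom_{\cM(A)}(F,G/\eps).
\end{equation}
\end{proposition}
\begin{proof}
The two sides agree when $A$ is a point. By \S\ref{sec:ksheaf}, it is enough to
prove that the left-hand side has the Mayer--Vietoris property for two compact
sets $A_1$, $A_2$.

(i) For a pair of open sets $(U_1,U_2)$ and $Y\in\cS(X)$, let $\Phi(Y)$ be the
total fiber of the square formed by the complexes $\RHom_{\cS(U)}(F,Y)$, for
$U=U_1\cup U_2$, $U_1$, $U_2$, $U_1\cap U_2$. It is an exact functor of $Y$.

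Call a set \emph{adapted} to the pair if, for $i=1,2$, it is contained in $U_i$
or disjoint from $U_i$. Assume that the $U_i$ are relatively compact and that
$Y$ is carried by an adapted closed set $Z$. By~\eqref{eq:inside}, each term of
the square is $\RHom_{\cS(X)}(F,Y)$ if $Z\subset U$, and is zero otherwise.
Hence $\Phi(Y)\simeq0$.

(ii) Let $U_i^1$ be a relatively compact neighborhood of $A_i$, and choose open
sets $U_i^1\Supset U_i^2\Supset U_i^3\supset A_i$. Let $\Phi_l$ be the functor
attached to $(U_1^l,U_2^l)$. It is enough to show that
$\Phi_1(G/\eps)\to\Phi_3(G/\eps)$ is zero for all small $\eps$.

For a given $i$, the three boundaries $\partial U_i^l$ are disjoint. So any
point of $X$ avoids $\partial U_1^l\cup\partial U_2^l$ for some $l$, and has a
neighborhood adapted to the $l$-th pair. We get a covering as in
Proposition~\ref{pro:part} by adapted open sets, the unbounded one being the
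complement of the closure of $U_1^1\cup U_2^1$. We list first the sets adapted
to the third pair, then those adapted to the second, then those adapted to the
first. This gives morphisms $Y''\to Y'\to Y=G/\eps$ with
\[
\Phi_3(Y'')\simeq0,\qquad\Phi_2(Y'')\isoto\Phi_2(Y'),\qquad
\Phi_1(Y')\isoto\Phi_1(Y).
\]
By the first two relations, $\Phi_2(Y')\to\Phi_3(Y')$ is zero. By the last one,
$\Phi_1(Y)\to\Phi_3(Y)$ factors through this morphism.
\end{proof}

\begin{corollary}\label{cor:lift}
Let $F,G\in\cS(X)$ and let $A$ be compact.
\bnum
\item Let $s\colon F\to G$ be a morphism in $\cM(A)$. For some $\eps>0$, the
morphism $s/\eps$ comes from $\cS(U)$, where $U$ is a neighborhood of $A$.
\item Assume that the germs of $F$ at the points of $A$ vanish. For some
$\eps>0$ and some neighborhood $U$ of $A$, one has $F/\eps\simeq0$ in $\cS(U)$.
\enum
\end{corollary}
\begin{proof}
(i) By~\eqref{eq:mv}, for some $\eps$ and $U$ there is $u\colon F\to G/\eps$ in
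$\cS(U)$ with image $\iota\circ s$. The image of $m\circ(u/\eps)$ is
$m\circ(\iota/\eps)\circ(s/\eps)=s/\eps$.

(ii) Cover $A$ by relatively compact open sets $O_1,\dots,O_{r-1}$ on which $F$
is null, and set $O_r=X\setminus A$. Then $C_iF\simeq0$ for $i<r$. Hence
$F/\eps$ is null on $X\setminus Z_r$.
\end{proof}

\subsection{Lifting of objects}

\begin{lemma}\label{le:glue}
Let $A_1,A_2$ be compact and let $G_1,G_2\in\cS(X)$. Let
$\theta\colon G_1\isoto G_2$ be an isomorphism in $\cS(W)$, where $W$ is a
neighborhood of $A_1\cap A_2$. Then there exist $\eps>0$, $G\in\cS(X)$ and
isomorphisms $\beta_i\colon G\isoto G_i/\eps$ in $\cS$ on a neighborhood of
$A_i$, such that $\beta_2=(\theta/\eps)\circ\beta_1$ on a neighborhood of
$A_1\cap A_2$.
\end{lemma}
\begin{proof}
We may take $W$ relatively compact. Choose disjoint relatively compact open
sets $O_1\supset A_1\setminus W$ and $O_3\supset A_2\setminus W$ with
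$O_1\cap A_2=O_3\cap A_1=\emptyset$. Set $O_2=W$ and
$O_4=X\setminus(A_1\cup A_2)$, and apply Proposition~\ref{pro:part}.

The isomorphism $C_2(\theta)$ is defined in $\cS(X)$. Let $v$ be the composition
$P_2G_1\to C_2G_1\isoto C_2G_2$. Its fiber is $C_1G_1$. Set
$D=\Cone(P_1G_2\to P_3G_2)$, so that there is a distinguished triangle
\[
C_2G_2\to D\to C_3G_2\xrightarrow{\ w\ }C_2G_2[1].
\]
Since $Z_1\cap Z_3=\emptyset$, we have $\RHom(C_3G_2,C_1G_1)\simeq0$. Hence
$w=v[1]\circ w'$ for some $w'$. We define $G$ by the triangle
\[
P_2G_1\to G\to C_3G_2\xrightarrow{\ w'\ }P_2G_1[1],
\]
and we complete $v$ and $\id_{C_3G_2}$ to a morphism of triangles by $G\to D$.
Consider
\[
G\leftarrow P_2G_1\to G_1/\eps,\qquad
G\to D\leftarrow P_3G_2\to G_2/\eps.
\]
The arrows of the first diagram are isomorphisms outside $Z_3\cup Z_4$, and
those of the second are isomorphisms outside $Z_1\cup Z_4$. They define
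$\beta_1$ and $\beta_2$.

The complement of $Z_1\cup Z_3\cup Z_4$ is a neighborhood of $A_1\cap A_2$
contained in $W$. On this set, $C_2\leftarrow P_2\to P_4$ are isomorphisms of
functors. By construction they identify $\beta_2\beta_1^{-1}$ with
$C_2(\theta)$, hence with $\theta/\eps$.
\end{proof}

\begin{proposition}\label{pro:realize}
Let $\cF\in\cM(X)$ have compact support. There exist a product
$Q=Q_{\eps_1}\star\dots\star Q_{\eps_r}$ and $G\in\cS(X)$ such that
$G\simeq\cF\star Q$ in $\cM(X)$. One can take $G$ carried by a compact set and
killed by $\tau_a$ for some real $a$.
\end{proposition}
\begin{proof}
Call a compact set $A$ \emph{good} if $G\simeq\cF\star Q$ in $\cM(A)$, for some
$G\in\cS(X)$ and some product $Q$ as above. Every point has a good compact
neighborhood.

(A) Gluing. Let $A_1$ and $A_2$ be good. After convolution we may assume that
the two products coincide. Let $\alpha_i\colon G_i\isoto\cF\star Q$ be the
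isomorphisms in $\cM(A_i)$. We are free to apply $(\,\cdot\,)/\eps$ to all these
data. By Corollary~\ref{cor:lift}~(i), we may thus assume that
$\alpha_2^{-1}\alpha_1$ comes from a morphism $\theta$ in $\cS(W)$, where
$W\supset A_1\cap A_2$. By Corollary~\ref{cor:lift}~(ii) applied to its cone,
we may assume that $\theta$ is an isomorphism.

Let $G,\beta_1,\beta_2$ be given by Lemma~\ref{le:glue}. The morphisms
$(\alpha_i/\eps)\circ\beta_i$ agree on $A_1\cap A_2$. By the Mayer--Vietoris
sequence they come from a morphism $G\to(\cF\star Q)/\eps$ in
$\cM(A_1\cup A_2)$, which is locally an isomorphism. So $A_1\cup A_2$ is good,
and all compact sets are good.

(B) Cut-off. Let $A$ be a compact neighborhood of the support of $\cF$, and let
$G'\simeq\cF\star Q$ in $\cM(A)$. By Corollary~\ref{cor:lift}~(ii) we may assume
that $G'$ is killed by some $\tau_a$ and is null on a relatively compact
neighborhood $W$ of $\partial A$. Apply Proposition~\ref{pro:part} to the
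covering $\Int A$, $W$, $X\setminus A$, and set $G=C_1G'$.

Since $C_2G'\simeq0$, we have $G\simeq G'/\eps$ near $A$. Thus $G$ and
$(\cF\star Q)/\eps$ are isomorphic in $\cM(\Int A)$. Both vanish outside a
compact subset of $\Int A$, so they are isomorphic in $\cM(X)$.
\end{proof}

\subsection{Torsion objects}
Consider the objects of $\cS(X)$ which are carried by a compact set and killed
by $\tau_a$ for some real $a$. By~\eqref{eq:hom} they form, up to isomorphism, a
triangulated subcategory of the homotopy category. We denote by $\cC$ its
idempotent completion, which is triangulated by~\cite{BS01}. We denote by
$P\mapsto\overline P$ the exact functor from $\cC$ to the idempotent completion
of the homotopy category of $\cM(X)$.

\begin{proposition}\label{pro:pers}
Let $P,P'\in\cC$. For $b\in\R$ set
\[
V_b=\Hom^*_{\cC}(P,T_bP'),\qquad
\overline V_b=\Hom^*(\overline P,T_b\overline{P'}).
\]
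Assume that the set $\Sigma=\{b\,;\,\overline V_b\neq0\}$ is finite. Then:
\bnum
\item $V_b\isoto V_{b'}$ if $b\leq b'$ and $]b,b']\cap\Sigma=\emptyset$,
\item $V_b=0$ if $]-\infty,b]\cap\Sigma=\emptyset$,
\item for any $b$ and for $\eta>0$ small, there is a long exact sequence
\[
\cdots\to V^j_{b-\eta}\to V^j_b\to\overline V^j_b\to V^{j+1}_{b-\eta}\to\cdots.
\]
\enum
\end{proposition}
\begin{proof}
(A) Continuity on the left. For objects carried by a compact set $A$, formulas
\eqref{eq:inside} and~\eqref{eq:mv} give
\[
\varinjlim_\eps\Hom^*(P,T_bP'/\eps)\isoto
\varinjlim_\eps\Hom^*(\overline P,T_b\overline{P'}/\eps).
\]
This extends to direct summands, hence to $\cC$. The right-hand side is
$\overline V_b$ because $\Sigma$ is finite. We get a long exact sequence
\begin{equation}\label{eq:left}
\cdots\to\varinjlim_{b'<b}V^j_{b'}\to V^j_b\to\overline V^j_b\to\cdots.
\end{equation}

(B) Continuity on the right. Let us prove that
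$V^j_b\isoto\varprojlim_{b'>b}V^j_{b'}$. We may assume that $b=j=0$ and that
$P,P'$ are sequences.

Let $u=(u_k)\in V_0$ vanish in each $V_{1/l}$. For each $l$, the image of $u_k$
in $\Hom(P_k,T_{2/l}P'_k)$ is defined and zero for almost all $k$. Let $l_k$ be
the largest $l\leq k$ for which this holds. Then $(2/l_k)_k$ is infinitesimal,
and $u=0$.

Now let $u^l\in V_{1/l}$ be a compatible family. A representative of $u^l$
gives morphisms $u_k^l\colon P_k\to T_{2/l}P'_k$. For each $l$ and almost all
$k$, the morphism $u_k^l$ induces $u_k^i$ for all $i\leq l$. Let $l_k$ be the
largest $l\leq k$ for which this holds. Then $(u_k^{l_k})_k$ is an element of
$V_0$ which induces the given family.

(C) On an open interval disjoint from $\Sigma$, the system $V^j$ is continuous
on both sides. It is therefore constant there by~\cite[Prop.~1.12.6]{KS90}.
Together with (B) this proves (i), and (iii) follows from~\eqref{eq:left}.
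Finally, if $\tau_a(P')=0$, then $V_{b-a}\to V_b$ is zero. Hence (i) implies
(ii).
\end{proof}

\section{Quantization of $C^0$-Lagrangian submanifolds}
In this section $L\subset X$ is a non-empty compact connected $C^0$-Lagrangian
submanifold (Definition~\ref{def:c0}). By Lemma~\ref{le:chart}, $L$ is covered
by the images of \emph{charts}, a chart being the following data:
\begin{equation}\label{eq:chart}
\left\{\parbox{0.82\textwidth}{
an open set $V\subset X$ and a topological open embedding $h\colon V\to X$ with
$h^{-1}(L)=V\cap0_N$,\\[0.5ex]
compactly supported Hamiltonian diffeomorphisms $\psi_k$ of $X$ which converge
to $h$ uniformly on $V$,\\[0.5ex]
quantizations $K_k$ of the $\psi_k$.}\right.
\end{equation}
Nothing is assumed on the $\psi_k$ outside $V$. By Lemma~\ref{le:degree}, the
sequence $(K_k)_k$ induces a linear equivalence $\cS_p\isoto\cS_{h(p)}$ for each
$p\in V$. We call $F=(K_kE)_k$ the \emph{local quantization} given by the chart.
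Its germs vanish on $h(V)\setminus L$.

\subsection{Unicity of the local quantization}
The next lemma is stated for $E$ at a point $p\in0_N$. By the equivalence
above, its conclusions in $\cS_p$ also hold for $F$ at the points of
$h(V)\cap L$.

\begin{lemma}\label{le:model}
\bnum
\item For $b>0$, the morphism $\tau_b(E)$ vanishes in $\cT(U)$ for some
neighborhood $U$ of $p$. Hence $E/\eps\simeq E\oplus T_{-\eps}E[1]$ in $\cS_p$.
\item One has $\RHom_{\cS_p}(E,E)\simeq\cor$.
\item Let $W$ be a direct sum of shifts of $\cor_{[0,\infty[}$. Then
$\RHom_{\cS_p}(E\star W,T_bE\star W)\simeq0$ for any real $b\neq0$.
\enum
\end{lemma}
\begin{proof}
(i) Choose a function $g\colon N\to[0,b]$ with $dg(p)\neq0$. Then $\tau_b(E)$
factors through $\cor_{\{t\geq g(x)\}}$, and
$p\notin\ms(\cor_{\{t\geq g(x)\}})$.

(ii) Let $u\in\Hom^j_{\cS(U)}(E,E)$, and let $R$ be as in Lemma~\ref{le:cut}.
If $R(u)=0$, then $u/\eps=0$ near $p$, so $\iota\circ u=0$. Since $\iota$ is a
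split monomorphism in $\cS_p$ by (i), the germ of $u$ is zero.

Now $\RHom(E_B/\eps,T_\delta E_B/\eps)\simeq\cor$ for $0\leq\delta<\eps$, with
generator $\tau_\delta$. Hence either $R(u)=0$, or $j=0$ and $R(u-\id)=0$.
Moreover $R(\id)\neq0$ for every $U$, so the germ of $\id$ is not zero.

(iii) We argue in the same way, with $\eps<|b|$. The objects
$(E_B/\eps)\star W$ and $T_{b+\delta}(E_B/\eps)\star W$ have disjoint supports
for $\delta$ small. Hence $R(u)=0$ for all $u$.
\end{proof}

Let $\mathbb G$ be the group of sequences $(c_k,d_k)_k$ in $\R\times\Z$, modulo
those for which $c$ is infinitesimal and $d_k=0$ for almost all $k$. It contains
$\R\times\Z$. It acts on the isomorphism classes of objects of $\cS(U)$ by
$F\mapsto T_cF[d]$.

\begin{proposition}\label{pro:unique}
Let $F$ and $F'$ be the local quantizations given by two charts whose images
contain $q\in L$. There is a unique $(c,d)\in\mathbb G$ such that
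$F'\simeq T_cF[d]$ in $\cS_q$.
\end{proposition}
\begin{proof}
(i) Set $p=h^{-1}(q)$ and $G_k=K_k^{-1}K'_kE$. Then
$\ms(G_k)=\psi_k^{-1}\psi'_k(0_N)$. By Lemma~\ref{le:degree}, the maps
$\psi_k'^{-1}\psi_k$ converge uniformly near $p$ to $h'^{-1}h$, and the inverse
image of $0_N$ by this limit is $0_N$. So there are a neighborhood $U$ of $p$
and $\delta_k\to0$ with $\ms(G_k)\cap U\subset\{|\xi|\leq\delta_k\}$.

By Lemmas~\ref{le:cut} and~\ref{le:small}, the object $R(G_k)$ is
$C\delta_k$-interleaved with $E_B\star M_k$, for a finite barcode $M_k$. Hence
$G/\eps\simeq E\star M$ in $\cS_p$. Applying $(K_k)_k$, and then exchanging the
two charts, we find sequences of finite barcodes $M,M'$ such that
\begin{equation}\label{eq:MM}
F'/\eps\simeq F\star M,\qquad F/\eps'\simeq F'\star M'
\qquad\text{in }\cS_q.
\end{equation}

(ii) It follows that $E\star Q_\eps\star Q_{\eps'}\simeq E\star M\star M'$ on a
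neighborhood of $p$. We apply Lemma~\ref{le:cut} to this neighborhood and
restrict to a point of the ball. For some $\eps''>0$ we get
\[
Q_{\eps''}\star Q_\eps\star Q_{\eps'}\simeq Q_{\eps''}\star M\star M'
\qquad\text{in }\cS_\pt.
\]
By~\eqref{eq:mult} and~\eqref{eq:stab},
$\sup_{\eta>0}\lim_\omega\nu_\eta(M_k)\nu_\eta(M'_k)=4$. Therefore
$\lim_\omega\nu_\eta(M_k)$ is at most $4$, and is constant for
$0<\eta\leq\eta_0$, say.

The bars of $M_k$ of length $\leq\eta_0$ thus form a null sequence, and the
other bars have at most four end points. By Lemma~\ref{le:model}~(i) with
$b=\eta_0$, the convolution of $E$ with one of these other bars splits on a
neighborhood of $p$ which does not depend on $k$. So $F\star M$ is, in $\cS_q$, a
finite direct sum of objects $F_l=T_{c_l}F[d_l]$.

(iii) By~\eqref{eq:MM} and Lemma~\ref{le:model}~(i), $F'$ is a direct summand
of $\bigoplus_lF_l$. Its identity is a sum of compositions $F'\to F_l\to F'$.
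The endomorphism rings of $F'$ and of $F_l$ are equal to $\cor$. Hence one of
these compositions is the identity, and $F'\simeq F_l$ for this $l$.

(iv) If $E\simeq T_cE[d]$ near $p$, then $Q_\eps\simeq T_cQ_\eps[d]$ in
$\cS_\pt$, as in (ii). This forces $(c,d)=0$ in $\mathbb G$, which proves the
unicity.
\end{proof}

\subsection{The Liouville class}
By Proposition~\ref{pro:unique}, the isomorphism classes of the germs
$T_cF[d]$ at the points of $L$ form a principal $\mathbb G$-covering
$\widetilde L\to L$. It does not depend on the charts. Let
$\rho\colon H_1(L;\Z)\to\mathbb G$ be its monodromy.

\begin{proposition}\label{pro:class}
The morphism $\rho$ takes its values in $\R\times\Z$ and does not depend on
$\omega$.
\end{proposition}
\begin{proof}
The monodromy $(c_k,d_k)_k$ along a loop is a finite sum of transition elements
between charts. Each of them is given by an isomorphism on some open set. Let
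$I_l\in\omega$ be the set of indices at which all these isomorphisms are
realized by $1/l$-interleavings.

Choose any integers $\kappa(k)\in I_k$ with $\kappa(k)\geq k$. Replacing
$\psi_k,K_k$ with $\psi_{\kappa(k)},K_{\kappa(k)}$, we get new charts, for which
the monodromy is $(c_{\kappa(k)},d_{\kappa(k)})_k$. So this sequence is equal to
$(c_k,d_k)_k$ in $\mathbb G$.

If $\lim_\omega(|c_k|+|d_k|)=\infty$, we can choose $\kappa$ such that
$|c_{\kappa(k)}|+|d_{\kappa(k)}|>|c_k|+|d_k|+1$ for all $k$. This is a
contradiction. Hence $(c_k,d_k)_k$ has an $\omega$-limit in $\R\times\Z$.
Finally, choose $\kappa$ such that $(c_{\kappa(k)},d_{\kappa(k)})$ converges to
this limit. The new charts then give the same monodromy for every ultrafilter.
\end{proof}

\begin{definition}
The \emph{Liouville class} $\lambda_L\in H^1(L;\R)$ is the first component of
$\rho$. We say that $L$ is \emph{exact} if $\lambda_L=0$.
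\end{definition}

\begin{remark}
Assume that $L$ is a smooth Lagrangian submanifold. Then one can use charts
which do not depend on $k$. In the proof of Proposition~\ref{pro:unique}, the
microsupport of $G_k$ near $p$ lies over $\{t=t_0\}$, where $t_0$ is the
difference between the two Legendrian lifts of $L$. The end points of $M$ belong
to $\{t_0-\eps,t_0\}$, and $\eps$ is arbitrarily small, so $c=t_0$. Hence
$\lambda_L$ is, up to the sign convention, the class of the Liouville form
restricted to $L$.
\end{remark}

\subsection{Existence of the quantization}

\begin{proposition}\label{pro:brane}
There exists $\cF\in\cM(X)$ with support $L$ such that:
\bnum
\item $\cF\star Q_{\eps_1}\star\dots\star Q_{\eps_r}\not\simeq0$ for all
$\eps_1,\dots,\eps_r>0$,
\item if $L$ is exact, then $\RHom_{\cM(X)}(\cF,T_b\cF)\simeq0$ for any real
$b\neq0$.
\enum
\end{proposition}
\begin{proof}
Let $\Gamma\subset\R\times\Z$ be the image of $\rho$. Choose a connected
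component $\widetilde L_0$ of $\widetilde L$. It is a principal
$\Gamma$-covering of $L$.

Since $\cor=\Z/2\Z$, the objects $\cor_{[c,\infty[}[d]$ have contractible spaces
of automorphisms. Under convolution they form the discrete group $\R\times\Z$.
In this way $\Gamma$ acts on $\cT_\pt$ and on $\cM$. The induced object
\[
W=\bigoplus_{(c,d)\in\Gamma}\cor_{[c,\infty[}[d]
\]
is a homotopy fixed point. So the functor $(\,\cdot\,)\star W$ is
$\Gamma$-invariant.

Let $\cG$ be the sheaf of spaces on $L$ formed by the objects of $\cM|_L$ whose
germs have their classes in $\widetilde L_0$, and by the isomorphisms between
them. By Lemma~\ref{le:model}~(ii), these germs have contractible spaces of
automorphisms. Hence $\cG$ is the sheaf of sections of $\widetilde L_0$, and the
homotopy quotient $\cG/\Gamma$ is the final sheaf on $L$.

The functor $(\,\cdot\,)\star W$ therefore defines an object of $\cM(L)$. It
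extends to a neighborhood of $L$, and is locally of the form $T_cF[d]\star W$.
After shrinking the neighborhood, it vanishes outside $L$. We let $\cF$ be its
extension by zero.

By Lemma~\ref{le:model}~(i), a germ on $L$ of the object in (i) has a direct
summand $T_cF[d]$, which is not zero. If $L$ is exact, then
$\Gamma\subset\{0\}\times\Z$. By Lemma~\ref{le:model}~(iii), the sheaf of
morphisms from $\cF$ to $T_b\cF$ then has zero stalks for $b\neq0$.
\end{proof}

\begin{theorem}\label{th:double}
Assume that $L$ is exact. For arbitrarily large $a$, there exist $P_a\in\cC$
and $d\in\Z$ such that
\bnum
\item $\overline{P_a}\simeq\cF\oplus T_a\cF[d]$,
\item $\tau_b(P_a)\neq0$ for $0\leq b<a$.
\enum
\end{theorem}
\begin{proof}
By Proposition~\ref{pro:brane}~(ii), we have
$\cF/\eps\simeq\cF\oplus T_{-\eps}\cF[1]$. For the same reason,
Proposition~\ref{pro:pers} applies to any two objects of $\cC$ whose images are
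finite sums of objects $T_c\cF[d]$.

(A) A small double. Let $G$ be given by Proposition~\ref{pro:realize}. Then
$\overline G$ is such a finite sum, and $\cF$ is one of its summands. Let $s$ be
the projector onto $\cF$. By Corollary~\ref{cor:lift}~(i)
and~\eqref{eq:inside}, for some $\eps$ the idempotent $s/\eps$ lifts to an
endomorphism $e$ of $Y=G/\eps$ in $\cC$.

By Proposition~\ref{pro:pers}~(iii), $e^2-e$ factors through
$\tau_\eta\colon T_{-\eta}Y\to Y$ for some $\eta>0$. Its $l$-th power factors
through $\tau_{l\eta}$, so it is nilpotent. As the characteristic is $2$, the
endomorphism $e^{2^l}$ is idempotent for $l$ large, and it still lifts
$s/\eps$. Its image is an object $P$ of $\cC$ with $\overline P\simeq\cF/\eps$.
After a translation and a shift, we get (i) with $a=\eps$.

(B) Doubling the distance. Let $P_a$ satisfy (i). We apply
Proposition~\ref{pro:pers} with $P=P'=P_a$, so that
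$\Sigma\subset\{-a,0,a\}$. We find that $V_b=0$ for $b<-a$, and that
\[
V_{-a}\isoto\overline V_{-a},\qquad V_{-a}\isoto V_b\quad\text{for }-a\leq b<0.
\]
Consider the morphism
\[
\overline{P_a}=\cF\oplus T_a\cF[d]\longrightarrow
T_{-a}\cF[-d]\oplus\cF=T_{-a}\overline{P_a}[-d]
\]
given by the identity of $\cF$. By the first isomorphism it lifts to a non-zero
morphism $u\colon P_a\to T_{-a}P_a[-d]$. By the second one, $\tau_b\circ u\neq0$
for $0\leq b<a$. So (i) implies (ii).

The image of the cone of $u$ is $T_{-a}\cF[-d]\oplus T_a\cF[d+1]$. After a
translation and a shift, this cone satisfies (i) with $2a$ in place of $a$. We
conclude by induction.
\end{proof}

\section{Applications to non-displaceability}
Let $L\subset X$ be a non-empty compact $C^0$-Lagrangian submanifold. Its class
$\lambda_L$ is defined on each connected component, and we may assume in the
proofs that $L$ is connected. The displacement energy $e(L)\in[0,\infty]$ is the
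infimum of $\int_0^1(\max H_s-\min H_s)\,ds$ over the compactly supported
Hamiltonians whose time-one map $\psi$ satisfies $\psi(L)\cap L=\emptyset$.

\begin{lemma}\label{le:energy}
Let $P\in\cC$ be such that $\overline P$ is an object of $\cM(X)$ supported in
$L$. Then $\tau_e(P)=0$ for any real $e>e(L)$.
\end{lemma}
\begin{proof}
Let $\psi$ displace $L$ with energy $<e$, and let $K$ be its quantization. Then
$\overline{KP}$ is supported in $\psi(L)$. Hence
$\Hom^*(\overline P,T_b\overline{KP})=0$ for all $b$. By
Proposition~\ref{pro:pers}~(ii), $\Hom^*(P,T_bKP)=0$ for all $b$. The result
follows from Theorem~\ref{th:gks}~(ii).
\end{proof}

\subsection{Non-displaceability: small energy}

\begin{theorem}\label{th:chekanov}
Any non-empty compact $C^0$-Lagrangian submanifold $L$ of $T^*N$ satisfies
$e(L)>0$.
\end{theorem}
\begin{proof}
Let $\cF$ be given by Proposition~\ref{pro:brane} and $G$ by
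Proposition~\ref{pro:realize}. Then $\overline G$ is supported in $L$ and is not
zero. If $e(L)=0$, Lemma~\ref{le:energy} gives $\tau_e(G)=0$ for all $e>0$.
By~\eqref{eq:hom}, $G$ is then a null sequence, which is a contradiction.
\end{proof}

\subsection{Non-displaceability: exact case}

\begin{theorem}\label{th:gromov}
Let $L$ be a non-empty compact $C^0$-Lagrangian submanifold of $T^*N$. Assume
that $\lambda_L=0$, which holds in particular if $H^1(L;\R)=0$. Then
$\psi(L)\cap L\neq\emptyset$ for any compactly supported Hamiltonian
diffeomorphism $\psi$.
\end{theorem}
\begin{proof}
By Theorem~\ref{th:double} and Lemma~\ref{le:energy}, we have $e(L)\geq a$ for
arbitrarily large $a$.
\end{proof}

\begin{corollary}\label{cor:R2n}
Let $L$ be a non-empty compact $C^0$-Lagrangian submanifold of $\R^{2n}$. Then
$\lambda_L\neq0$, and hence $H^1(L;\R)\neq0$. In particular, for $n\geq2$, $L$
is not homeomorphic to a sphere.
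\end{corollary}
\begin{proof}
Any compact subset of $\R^{2n}$ is displaceable.
\end{proof}

\begin{corollary}
If $T^*N$ contains a non-empty compact exact $C^0$-Lagrangian submanifold $L$,
then $L$ meets every fiber. In particular $N$ is compact.
\end{corollary}
\begin{proof}
Otherwise the projection of $L$ is a proper compact subset of the connected
manifold $N$. There is a function $g$ on $N$ without critical points on this
subset. The translation by a large multiple of $dg$, suitably cut off,
displaces $L$.
\end{proof}

\begin{corollary}
Let $Y$ be a symplectic manifold of dimension $2n$ which contains a non-empty
compact Lagrangian submanifold with vanishing first Betti number. Then there is
no symplectic homeomorphism from $Y$ onto an open subset of $\R^{2n}$.
\end{corollary}
\begin{proof}
The image of this submanifold would be $C^0$-Lagrangian, which contradicts
Corollary~\ref{cor:R2n}.
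\end{proof}

This applies to any neighborhood of the zero-section of $T^*S^n$ for $n\geq2$,
and to the exotic symplectic structure on $\R^6$ of~\cite{Mu90}.

\begin{remark}
For a smooth compact exact Lagrangian $L\subset T^*N$, the projection $L\to N$
is a homotopy equivalence (see~\cite{Gu23} and the references there). We do not
prove this for $C^0$-Lagrangian submanifolds.
\end{remark}

\appendix
\section{Appendix: Symplectic homeomorphisms}

\begin{definition}[see \cite{HLS15}]\label{def:c0}
A homeomorphism between two symplectic manifolds is \emph{symplectic} if, in a
neighborhood of each point, it is a uniform limit of smooth symplectic
embeddings. A subset $L$ of $X$ is a \emph{$C^0$-Lagrangian submanifold} if each
of its points lies in the image of a symplectic homeomorphism $h$, from an open
set $V\subset T^*\R^n$ onto an open subset of $X$, such that
$h^{-1}(L)=V\cap0_{\R^n}$.
\end{definition}

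The next lemma shows in particular that the inverse of a symplectic
homeomorphism is symplectic. So the direction of the charts does not matter.

\begin{lemma}\label{le:degree}
Let $\psi_k\colon V\to X$ be open embeddings which converge uniformly to an open
embedding $h$. Let $V'\Subset V''\Subset V$ be open. For $k$ large one has
$\psi_k(V')\subset h(V'')$ and $h(V')\subset\psi_k(V'')$. Moreover
$\psi_k^{-1}$ converges to $h^{-1}$ uniformly on $h(V')$.
\end{lemma}
\begin{proof}
The first inclusion follows from the compactness of $\overline{V'}$. For the
second one, let $D\subset V''$ be a small closed ball and let $D'$ be a smaller
concentric ball. The map $h|_D$ has degree $\pm1$ over the points of $h(D')$,
which are at positive distance from $h(\partial D)$. For $k$ large, $\psi_k|_D$
has the same degree there, so $h(D')\subset\psi_k(D)$. We then cover
$\overline{V'}$ by finitely many such balls $D'$. The last assertion follows
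from the uniform continuity of $h^{-1}$ on $h(\overline{V''})$.
\end{proof}

\begin{lemma}\label{le:chart}
Each point $q$ of a $C^0$-Lagrangian submanifold of $X$ lies in the image of a
chart in the sense of~\eqref{eq:chart}.
\end{lemma}
\begin{proof}
Choose an open embedding $\R^n\subset N$ such that $q\in T^*\R^n$. Let
$h=\lim h_k$ be as in Definition~\ref{def:c0}, and regard its source as a subset
of $T^*\R^n\subset X$. We may assume that this source is a ball centered at
$h^{-1}(q)$ and that all the $h_k$ send it into $T^*\R^n$.

Let $V$ be a smaller concentric ball. By the extension after restriction
principle~\cite{EH89}, $h_k|_V$ extends to a compactly supported Hamiltonian
diffeomorphism $\psi_k$ of $T^*\R^n$, hence of $X$. Theorem~\ref{th:gks} gives
the $K_k$.
\end{proof}

\end{document}
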